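\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}

\newcommand{\ket}[1]{| #1 \rangle}
\newcommand{\bra}[1]{\langle #1 |}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\side}{\operatorname{side}}
\renewcommand{\d}{\mathrm{d}}

\title{Classical simulation of adiabatic evolution with a constant gap in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We give a classical algorithm for the adiabatic evolution of spins on an $L\times L$ grid, when the ground state is unique and the gap is independent of $L$. Along any path of polynomial length that starts from a product state, it computes few-spin expectation values in time
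$$ \exp\big(e^{O(\sqrt{\log L})}\big)=\exp\big(L^{o(1)}\big). $$
Such evolution is therefore not universal for quantum computation, unless every problem in BQP, factoring included, has a classical $\exp(n^{o(1)})$-time algorithm. This answers, in two dimensions, a question left open by Hastings. The conclusion persists under dephasing noise and measurement feedback that keep the system in a gapped ground state. The proof uses an information estimate from OpenAI's recent work on the area law.
\end{abstract}

Consider spins on an $L\times L$ grid that obey a slowly driven stochastic Schr\"odinger equation,
\begin{equation}
\label{sse}
\varepsilon\,\d X(s)=-\big(iH(s)+\tfrac12\Gamma(s)^2\big)X(s)\,\d s-i\sqrt\varepsilon\,\Gamma(s)X(s)\,\d B_s,\quad s\in(0,1).
\end{equation}
Here $H(s)$ is a nearest-neighbour Hamiltonian with a unique ground state $\psi(s)$, the self-adjoint operator $\Gamma(s)$ annihilates $\psi(s)$, and $B_s$ is a Brownian motion. By the adiabatic theorem of Fraas \cite{Fraas} the solution follows $\psi(s)$, with a tunneling probability of order $\varepsilon$. That theorem was intended as a first step towards adiabatic control with feedback. We ask what such control can achieve. Can it reach a state whose properties a classical computer cannot predict?

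If the gap may close like an inverse power of $L$, adiabatic evolution is universal for quantum computation \cite{ADKLLR}. Much less is known when the gap is independent of $L$, even for $\Gamma=0$. Efficient classical algorithms are available
\begin{enumerate}
\item[(i)] on a chain, for paths of polynomial length (Hastings \cite{Hastings});
\item[(ii)] in higher dimensions, for local observables and short paths (Osborne \cite{Osborne}).
\end{enumerate}
Hastings left open the computational power of long paths in more than one dimension; see also \cite{AGIK}. On a long path information has time to cross the system, so the light cones behind (ii) do not help. Treating the columns of the grid as the sites of a chain requires a bond dimension exponential in $L$. Two recent preprints by OpenAI prove the area law for gapped ground states on the grid \cite{OA1} and the existence of PEPS approximations of polynomial bond dimension \cite{OA2}. They give no method to find or to contract the tensors, and contraction is \#P-hard in general \cite{SWVC}.

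We show that in two dimensions every gapped path of polynomial length can be followed classically in time $\exp(L^{o(1)})$. Only the gap of the full Hamiltonian is assumed. A constant gap thus rules out universal computation with polynomial overhead and a few-spin read-out, unless $n$-bit integers can be factored classically in time $\exp(n^{o(1)})$.

The algorithm maintains a renormalization circuit, in the sense of Vidal \cite{Vidal}, that takes several copies of $\psi(s)$ to an almost product state. In each round the state is paired with its complex conjugate. A positivity argument then gives explicit gates that cut the entanglement across the sides of a tile. The marginals needed to compute the gates are recovered from $H(s)$ by a small eigenvalue problem. This lets us renew the gates one by one, so errors do not accumulate along the path.

Several ingredients have precedents. Kim and Ranard \cite{KR} use doubling to create boundaries, for states that satisfy the exact entanglement bootstrap axioms. Coble and Coudron \cite{CC} use, for shallow circuits, the fact that a sufficiently likely postselection leaves little entanglement. Diagonalization on strings of low weight is the method of Bravyi, Gosset and Liu \cite{BGL}. Removing accumulated error with the Hamiltonian is already part of \cite{Hastings}.

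Section~\ref{calculus} contains two lemmas on cutting entanglement, which involve no geometry. Section~\ref{basic} lists the assumptions, derives the consequence of the gap that we need, and states the simulation theorem. Section~\ref{schrodinger} treats Eq.~(\ref{sse}) and feedback. The algorithm and its proof are in Section~\ref{main}.

\begin{rem}
Apart from standard facts, the proof relies on one result that we do not reprove. It is Proposition~\ref{import} below, which is taken from the preprint \cite{OA2} and rests on \cite{OA1}.
\end{rem}

The sites of the grid $\Lambda$ are the centres of the unit squares in $[0,L]^2$, and each carries a qudit $\mathbb C^d$. Distances are measured in the supremum norm. A plane region also stands for the qudits in it, $\dim Z$ is the dimension of their Hilbert space, and $\rho_Z$ is the reduced state. We write $\ket0$ for $\ket{0\dots0}$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. The constants $c,C>0$ do not depend on $L$. We assume that $L$ is large, since bounded $L$ can be handled by direct diagonalization. Throughout,
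$$ J=\big\lceil\sqrt{\log_2L}\,\big\rceil,\qquad u=2^J .$$
Thus $u=L^{o(1)}$, while $u$ exceeds every fixed power of $\log L$.

\section{A calculus of independent regions}
\label{calculus}

For a unit vector $\varphi$ and disjoint subsystems $X,Y$ we write
$$ X\perp_\eta Y\quad\text{if}\quad\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\le\eta. $$
Moving $\varphi$ by $\eta'$ in norm increases $\eta$ by at most $6\eta'$. The errors add under tensor products of states. We use three standard facts \cite{Watrous}.
\begin{itemize}
\item \emph{Uhlmann's theorem.} Let $\|\rho-\rho'\|_1\le\eta$. Any purification of $\rho$, with an auxiliary system in the state $\ket0$ adjoined, is within $\sqrt\eta$ of a purification of $\rho'$. Given purifications of both in one space, a unitary on the purifying system brings them within $\sqrt\eta$. It is found by a polar decomposition.
\item \emph{The Powers--St{\o}rmer inequality}, $\|\sqrt\rho-\sqrt{\rho'}\|_2^2\le\|\rho-\rho'\|_1$.
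\item The operator inequality $\rho_{YZ}\le(\dim Z)\,\rho_Y\otimes1_Z$.
\end{itemize}

The \emph{double} of $\varphi$ is $\Phi=\varphi\otimes\bar\varphi$, where the bar is complex conjugation in the product basis. We identify the doubled Hilbert space with the Hilbert--Schmidt operators on the original one, so that $\Phi=\ket\varphi\bra\varphi$.

\begin{lem}[Removing an island]
\label{island}
There is an absolute constant $\eta_0>0$ with the following property. Let $M,A_+,A_-,Z$ be disjoint subsystems, let $N_+\supseteq A_+$ and $N_-\supseteq A_-$ be disjoint, and let $M\cup N_+\cup N_-\subseteq N\subseteq G$. Suppose that in the state $\varphi$
\begin{equation}
\label{hyp}
A_\pm\perp_{\eta_0}N_\pm^c,\qquad M\perp_{\eta_0}(MA_+A_-Z)^c,\qquad N\perp_\eta G^c .
\end{equation}
Then there are contractions $K_\pm$ on the doubles of $N_\pm$, a unit vector $m$ on the double of $M$, and a unitary $U$ on the double of $G$, such that the operator
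\begin{equation}
\label{cut}
K=\ket0\bra m\,K_+K_-
\end{equation}
satisfies
$$ a:=\|K\Phi\|\ge\frac1{2\dim Z},\qquad\|U\Phi-a^{-1}K\Phi\|\le\frac{\sqrt{2\eta}}a. $$
The unitary $U$ can be computed from $\rho_G$ in time polynomial in $\dim G$.
\end{lem}

The point is that $\eta_0$ need not be small compared with $1/\dim Z$.

\medskip\noindent
{\bf Proof:}
We write $\approx$ for errors that vanish with $\eta_0$, uniformly in all dimensions.

By the first hypothesis and Uhlmann's theorem there are isometries $V_\pm$ from $N_\pm\setminus A_\pm$ into auxiliary systems $A_\pm'A_\pm''$, and unit vectors $\Omega_\pm$ on $A_\pm A'_\pm$, with
$$ V_\pm\varphi\approx\ket{\Omega_\pm}\bra{\Omega_\pm}V_\pm\varphi .$$
They can be computed from $\rho_{N_\pm}$, because $N_\pm^c$ may be replaced by any system purifying $\rho_{N_\pm}$. Let $\varrho_\pm$ be the marginal of $\Omega_\pm$ on $A'_\pm$. For an operator $T$ on $N_\pm$ put
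$$ K_\pm(T)=\ket0\bra0_{A_\pm}\otimes V_\pm^*\Big(\sqrt{\varrho_\pm}\otimes\bra{\Omega_\pm}V_\pm TV_\pm^*\ket{\Omega_\pm}\Big)V_\pm. $$
This is a contraction in the Hilbert--Schmidt norm, since $\|\sqrt{\varrho_\pm}\|_2=1$. We take $m=\sqrt{\rho_M}$.

Let $V,\Omega,\varrho$ denote the tensor products over the two signs. Put $X=(A_+A_-)^c$ and $\zeta=\bra\Omega V\varphi$. Then
$$ K_+K_-\Phi=\ket0\bra0\otimes\Theta,\qquad\Theta=V^*\big(\sqrt\varrho\otimes\ket\zeta\bra\zeta\big)V\ge0. $$
We have $V\varphi\approx\Omega\otimes\zeta$, hence $\|\zeta\|\approx1$ and $V\rho_XV^*\approx\varrho\otimes\ket\zeta\bra\zeta$ in trace norm. The Powers--St{\o}rmer inequality gives $\Theta\approx\sqrt{\rho_X}$ in Hilbert--Schmidt norm.

Write $X=MYZ$ and $D=\dim Z$. By the second hypothesis and Uhlmann's theorem there is a state $\rho'\approx\rho_X$ whose marginal on $MY$ is exactly $\rho_M\otimes\rho_Y$. Then $\rho'\le D\,\rho_M\otimes\rho_Y\otimes1_Z$. The square root is operator monotone and $\Theta$ is exactly positive, so
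$$ a\ge\tr\Big[\Theta\,\big(\sqrt{\rho_M}\otimes\sqrt{\rho_Y}\otimes D^{-1/2}1_Z\big)\Big]\ge D^{-1}\tr\big[\Theta\sqrt{\rho'}\big]. $$
The last trace is $\approx\tr\rho_X=1$. It is therefore at least $1/2$ for small $\eta_0$.

The contraction $K$ acts on the double of $N$. By the third hypothesis, the marginals of $\Phi$ and $a^{-1}K\Phi$ on the double of $G^c$ differ by at most $2\eta/a^2$. Uhlmann's theorem supplies $U$. It maximizes $\mathrm{Re}\tr[U^*K(\rho_G\otimes\bar\rho_G)]$, so it can be computed from $\rho_G$.
\hfill$\square$

\medskip
The next lemma shows that removing islands along the boundary of a region $F$ leaves it with a small Schmidt rank.

\begin{lem}[Rank after cutting]
\label{rank}
Let $\Phi$ be a unit vector on qudits partitioned into $X,E,Y$, and let $X\subseteq F\subseteq X\cup E$. Let $M,Z$ be sets of qudits with $E\subseteq M\cup Z$, and suppose that $(X\setminus Z)\perp_\eta(Y\setminus Z)$. Let $K_X,K_Y$ be contractions on $X,Y$, and let $m$ be a unit vector on $M$. Then, for every integer $r\geq1$, the vector $\ket0\bra m\,K_XK_Y\Phi$ is within
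$$ \sqrt\eta+(\dim Z)^2/\sqrt r $$
of a vector of Schmidt rank at most $r$ between $F$ and $F^c$.
\end{lem}
{\bf Proof:}
Apply Uhlmann's theorem and project the auxiliary system on $\ket0$. At a cost $\sqrt\eta$ this replaces $\Phi$ by a vector $\Phi'$ whose marginal on $(X\cup Y)\setminus Z$ is bounded above by $\rho_{X\setminus Z}\otimes\rho_{Y\setminus Z}$. For product basis vectors $i$ of $Z$ and $k$ of $E\setminus M\subseteq Z$ put
$$ \chi_{ik}=\big(\bra k\otimes\bra m\big)K_XK_Y\ket i\bra i\,\Phi' . $$
The marginal of $\ket i\bra i\Phi'$ on $XY$ is bounded by a product of positive operators on $X$ and on $Y$, each of trace at most one. This remains true after applying $K_XK_Y$. A partial inner product with a unit vector is bounded by the partial trace. Hence
$$ \ket{\chi_{ik}}\bra{\chi_{ik}}\le\alpha\otimes\beta $$
for positive operators $\alpha,\beta$ on $X\setminus M$ and $Y\setminus M$ of trace at most one.

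It follows that $\chi_{ik}=(\sqrt\alpha\otimes\sqrt\beta)x$ with $\|x\|\le1$. As a matrix this is $\sqrt\alpha\,x\,(\sqrt\beta)^{T}$, whose trace norm is at most $\|\sqrt\alpha\|_2\|\sqrt\beta\|_2\le1$. The Schmidt coefficients $s_1\ge s_2\ge\dots$ of $\sum_{i,k}\ket0\otimes\ket k\otimes\chi_{ik}$ therefore sum to at most $(\dim Z)^2$. Finally, $\sum_{l>r}s_l^2\le s_r\sum_ls_l\le(\dim Z)^4/r$.
\hfill$\square$

\section{Assumptions and basic results}
\label{basic}

We fix the local dimension $d\ge2$ and a number $\gamma>0$.
\begin{ass}
\begin{enumerate}
\item[(A)] $H(s)$ is a sum of one Hermitian term for each site and each nearest-neighbour pair of $\Lambda$. Every term has norm at most $1$.
\item[(B)] $H(s)$ has a unique ground state $\psi(s)$ and a gap at least $\gamma$.
\item[(C)] $\psi(0)=\ket0$ and $\|H(s)-H(s')\|\le L^C|s-s'|$. At rational $s$ the terms of $H(s)$ can be computed to any number of digits in polynomial time.
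\end{enumerate}
\end{ass}

Condition (C) allows each interaction to vary polynomially many times. Uniqueness in (B) is essential, because transport of a degenerate ground space is universal at constant gap \cite{BF}. A single Hamiltonian satisfying (A) and (B) will be called \emph{admissible}. It obeys the Lieb--Robinson bound \cite{LR}, and its ground state clusters exponentially \cite{HK,NS}: for operators with arbitrary supports at distance $\lambda$,
\begin{equation}
\label{cluster}
|\langle O_1O_2\rangle-\langle O_1\rangle\langle O_2\rangle|\le L^Ce^{-c\lambda}\|O_1\|\,\|O_2\|.
\end{equation}

Section~\ref{calculus} requires independence in trace norm, which is much stronger than (\ref{cluster}). We obtain it from the following bound on conditional mutual information. It is the lemma ``Conditional information of one cell'' in \cite[Section 3.2]{OA2}, with the separation constant there set to one.

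\begin{prop}[OpenAI]
\label{import}
There are constants $C,\kappa$, depending only on $d$ and $\gamma$, such that the following holds in the ground state of every admissible Hamiltonian. Tile the plane by an axis-parallel grid of squares of side $\ell\ge1$. Let $Q$ be one cell, let $B$ be any union of other cells, and let $Y\subseteq\Lambda\setminus(B\cup Q)$ have distance at least $\ell$ from the closed cell $Q$. Then
$$ I(Q:Y\,|\,B)\le C(1+\log\ell)^\kappa. $$
\end{prop}

For a non-empty set $P$ of at most $16$ points in the plane and $\omega>0$, put
$$ \sigma_{P,\omega}(p)=\omega+\theta\dist(p,P),\qquad\theta=10^{-3}. $$
The next proposition is a version, with exponentially small error, of the estimate for tapering separations in \cite[Section 3]{OA2}. The use of a spectral filter to improve an information bound is from there; see \cite{Storage} for a related two-copy argument. We include a proof because we need this precision.

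\begin{prop}[Independence across wedges]
\label{wedge}
Let $\psi$ be the ground state of an admissible Hamiltonian, and let $\omega\ge u$. Suppose that $X,Y\subseteq\Lambda$ satisfy $|p-p'|\ge\sigma_{P,\omega}(p)/4$ for all $p\in X$, $p'\in Y$. Then $X\perp_\eta Y$ with $\eta=e^{-c\omega}$.
\end{prop}
{\bf Proof:}
We may assume that both sets are non-empty. Write $\sigma=\sigma_{P,\omega}$ and $\lambda=\omega/32$. Let $X_1,Y_1$ consist of the sites within distance $\lambda$ of $X,Y$. They satisfy the hypothesis with $\sigma/8$ in place of $\sigma/4$.

For each $p\in X_1$ take the dyadic square containing $p$ whose side lies in $(\sigma(p)/32,\sigma(p)/16]$. Its distance from $Y_1$ is at least its side. Such a square of side $\ell$ is within $32\ell/\theta$ of $P$, so there are $O(1)$ of each size and $O(\log L)$ in all. List the maximal ones in order of decreasing size. The predecessors of each square form a union of cells of its own grid. The chain rule and Proposition~\ref{import} give
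$$ I(X_1:Y_1)\le\mu:=C(\log L)^{\kappa+1}. $$

The fidelity of $\rho_{X_1Y_1}$ and $\rho_{X_1}\otimes\rho_{Y_1}$ is therefore at least $e^{-\mu/2}$. By Uhlmann's theorem there is an isometry $V$ from $B=\Lambda\setminus X_1Y_1$ into two systems $B_1B_2$ such that $V\psi$ has at least this overlap with a product vector for $X_1B_1|B_2Y_1$. Its marginal on $X_1B_1$ has purity $z\ge e^{-2\mu}$. Take two copies, $\Psi=\psi\otimes\psi$. Let $S$ swap the copies of $X_1$, and let $T$ be the swap of the copies of $B_1$, pulled back by $V\otimes V$. Then $T$ is a contraction supported on $B$, and $z=\langle\Psi,TS\Psi\rangle$.

Let $H_2$ be the Hamiltonian of the two copies, shifted so that $H_2\Psi=0$, and put $H_2'=SH_2S$. Let $f$ be the centred Gaussian density of variance $\lambda$. The gap and the identity $H_2'S\Psi=0$ give
$$ z\Psi=\int f(t)\,e^{itH_2}Te^{-itH_2'}\,\d t\;S\Psi+O(e^{-c\lambda}). $$
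The integrand contains the product of $e^{itH_2}Te^{-itH_2}$ and $e^{itH_2}e^{-itH_2'}$. The second factor is generated by the Heisenberg evolution of $H_2-H_2'$, which is supported within distance one of $B$. For $|t|\le c\lambda$ the Lieb--Robinson bound thus lets us restrict both Hamiltonians to the sites within $\lambda/2$ of $B$. The remaining times have weight $O(e^{-c\lambda})$. Hence
$$ \|z\Psi-T'S\Psi\|\le L^Ce^{-c\lambda} $$
for a contraction $T'$ supported at distance at least $\lambda/2$ from $X\cup Y$.

Let $O$ act on the first copy of $XY$, with $\|O\|\le1$. By (\ref{cluster}) for $H_2$, up to errors $L^Ce^{-c\lambda}$,
$$ z^2\langle O\rangle\simeq\langle ST'^*T'S\;SOS\rangle\simeq\langle ST'^*T'S\rangle\langle SOS\rangle\simeq z^2\langle SOS\rangle. $$
Now $\langle O\rangle=\tr O\rho_{XY}$ and $\langle SOS\rangle=\tr O(\rho_X\otimes\rho_Y)$. The claim follows because $L^Cz^{-2}=e^{o(u)}$.
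\hfill$\square$

\begin{thm}
\label{simulation}
Let $H(s)$, $s\in[0,1]$, satisfy (A)--(C). For any set of at most $u$ sites, a deterministic classical algorithm computes the reduced state of $\psi(1)$, to accuracy $e^{-u}$ in trace norm, in time
$$ \exp(u^C)=\exp\big(e^{O(\sqrt{\log L})}\big). $$
In particular, suppose that a problem with $n$-bit inputs is decided by such an evolution, with $L$ polynomial in $n$, followed by a measurement of $O(\log n)$ spins. Then it can be decided classically in time $\exp(n^{o(1)})$.
\end{thm}

This follows from Theorem~\ref{full}, which updates a classical description of the ground state whenever the state changes by at most $\delta=\exp(-u^{17})$. Indeed, by the variational principle and the gap, the projections on $\psi(s)$ and $\psi(s')$ differ in trace norm by at most $(8\|H(s)-H(s')\|/\gamma)^{1/2}$. So $L^C\delta^{-2}$ updates, each with $S=\emptyset$, lead from $s=0$ to $s=1$.

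\section{Stochastic Schr\"odinger equation and feedback}
\label{schrodinger}

To apply Theorem~\ref{simulation} to Eq.~(\ref{sse}) we only need the dependence on $L$ in the first order expansion of \cite{AFGG,Fraas}.

\begin{prop}
Assume (A)--(C). Let $H,\Gamma$ be $C^2$ families which, with their first two derivatives, are bounded by $L^C$. Let $\Gamma(s)$ be self-adjoint with $\Gamma(s)\psi(s)=0$, and let $X(0)=\ket0$. Then the output of Theorem~\ref{simulation} differs from the reduced state of $X(1)$ by at most $e^{-u}+L^C\sqrt\varepsilon$ in mean trace norm.
\end{prop}
{\bf Proof:}
Subtract the ground state energy from $H$, and choose phases with $\langle\psi,\dot\psi\rangle=0$. The operator $A=-iH-\Gamma^2/2$ is dissipative and preserves $\psi^\perp$, where $|\langle x,Ax\rangle|\ge\gamma\|x\|^2$. Hence $y=A^{-1}\dot\psi$ and $\dot y$ are bounded by $L^C$. The vector $v=\mathbb E X-\psi-\varepsilon y$ solves $\varepsilon\dot v=Av-\varepsilon^2\dot y$, so $\|v\|\le L^C\varepsilon$. Since $\|X\|=1$, we get $\mathbb E\|X-\psi\|^2=2\,\mathrm{Re}\langle\psi,\psi-\mathbb EX\rangle\le L^C\varepsilon$.
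\hfill$\square$

\medskip
We can also let the path depend on measurement results. A \emph{feedback protocol} starts from $\ket0$ and has polynomially many stages. They are chosen by a classical polynomial time controller that knows the earlier outcomes. A stage either transports the state adiabatically along a path of admissible Hamiltonians, with the regularity in (C), or makes a generalized measurement of $O(\log L)$ spins. We call the protocol \emph{gapped} if, initially and after each measurement, the controller supplies an admissible Hamiltonian whose ground state is the conditional state.

\begin{thm}
The measurement record of a gapped feedback protocol can be sampled classically, to accuracy $e^{-u}$ in total variation, in time $\exp(u^C)$.
\end{thm}
{\bf Proof:}
We keep a description of the conditional state in the sense of Theorem~\ref{full}. Transport is handled as before. At a measurement we compute the probabilities to accuracy $\delta$, discard outcomes whose computed probability is below $2\delta$, and sample from the rest. The total error from all stages is at most $L^C\delta$.

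The selected Kraus operator $A$ has $\|A\psi\|^2\ge\delta$. Let $S$ consist of the sites within distance $u^{18}$ of its support, so that $|S|\le u^{37}$. By (\ref{cluster}), the marginals of $\psi$ and $A\psi/\|A\psi\|$ on $S^c$ differ by at most $L^Ce^{-cu^{18}}/\delta\le\delta$. Part 3 of Theorem~\ref{full} now updates the description.
\hfill$\square$

\section{Full algorithm and its proof}
\label{main}

\begin{thm}
\label{full}
Put $\delta=\exp(-u^{17})$. There is a notion of classical description of a state, of size $\exp(u^C)$, with the following properties.
\begin{enumerate}
\item The state $\ket0$ has an explicit description.
\item From an admissible Hamiltonian and a description of its ground state, the reduced state on any $u$ sites can be computed to accuracy $\delta$.
\item Let $H,H'$ be admissible, with ground states $\psi,\psi'$. Suppose that their marginals outside a set $S$ of at most $u^{37}$ sites differ by at most $\delta$ in trace norm. Then a description of $\psi'$ can be computed from $H'$, $S$ and a description of $\psi$.
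\end{enumerate}
Both computations are deterministic and take time $\exp(u^C)$.
\end{thm}

A description will be a circuit of fixed layout whose gates satisfy local conditions. We define it, prove three lemmas, and then prove the theorem. The parameters are
$$ a_0=\exp(-u^4),\qquad R=u^{18},\qquad b=u^{19},\qquad q=u^{38},\qquad n=uL^2 .$$
There are two microscopic lengths, $u$ and $R$. The first controls the amplitude $a$ in Lemma~\ref{island}, and the second makes the errors much smaller than that amplitude.

\paragraph{Tilings.}
We define scale functions $r_j$ and tilings $\mathcal T_j$ of the plane for $j=J,\dots,0$. Start with the constant $r_J=2^{J^2}\ge L$. Let $\mathcal T_j$ consist of the maximal dyadic squares $F$ with $\side F\le\min_Fr_j$. Let $V_j$ be the set of their corners, and put
$$ r_{j-1}(p)=\max\{1,\dist(p,V_j)/b\}. $$
Each $r_j$ is $1/b$-Lipschitz. Maximality and the bound $\dist(p,V_j)\le\side F$ give, for $p\in F\in\mathcal T_j$,
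\begin{equation}
\label{scale}
\side F\le r_j(p)\le3\side F,\qquad r_{j-1}(p)\le\max\{1,r_j(p)/b\}.
\end{equation}
So $\mathcal T_{j-1}$ refines $\mathcal T_j$, the tiles of $\mathcal T_0$ are unit squares, and one tile of $\mathcal T_J$ contains $\Lambda$. The sides of touching tiles differ by a factor of at most two.

A tile of $\mathcal T_{j-1}$ with side $\ell$ lies within $3b\ell$ of $V_j$. Only $O(1)$ points of $V_j$ can be nearest to a point of a given $F\in\mathcal T_j$. Hence $F$ contains $O(b^2)$ tiles of $\mathcal T_{j-1}$ of each size, and $O(b^2J^2)$ in all.

An \emph{edge} of $\mathcal T_j$ is an intersection of two tiles that has positive length. A tile has at most eight edges. The \emph{diamond} of an edge $e$ is the open square with diagonal $e$. It lies in the union of the two tiles at $e$, and different diamonds are disjoint.

\paragraph{Regions at an edge.}
Call $e$ \emph{long} if its length is at least $256R$. Its two \emph{poles} are its points at distance $100R$ from its ends. Let $P_e$ be the set of poles, let $I$ be the segment between them, and put $\sigma_e=\sigma_{P_e,u}$. Let $h(p)$ be the signed height of $p$ above the line through $e$. Among the points whose orthogonal projection on this line lies in $I$, define
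$$ M=\{|h|\le3\sigma_e\},\qquad A_\pm=\{3\sigma_e<\pm h\le5\sigma_e\}. $$
For a region $X$ write $X^\circ=\{p':|p-p'|<\sigma_e(p)\text{ for some }p\in X\}$, and put
\begin{align*}
N_\pm&=A_\pm^\circ,& N&=\{\dist(\cdot,I)\le7\sigma_e\},\\
Z&=M^\circ\setminus(M\cup A_+\cup A_-),& G&=\{\dist(\cdot,I)\le9\sigma_{P_e,R}\}.
\end{align*}
Thus $M$ is a thin lens along $I$, flanked by the strips $A_\pm$, and $Z$ closes its two tips. We add a subscript $e$ when needed. Since the functions $\sigma$ are $\theta$-Lipschitz, the regions have these properties.
\begin{enumerate}
\item[(G1)] $N_\pm\subseteq\{\pm h\ge\sigma_e\}$, and $M^\circ\cup N_+\cup N_-\subseteq N$. Every $p\in N$ is at distance at least $\sigma_{P_e,R}(p)$ from $G^c$.
\item[(G2)] $Z$ lies within $6u$ of the poles. Indeed, a point of $Z$ does not project on $I$, so it satisfies $\dist(p,P_e)=\dist(p,I)\le5\sigma_e(p)$.
\item[(G3)] $G$ lies in the diamond of $e$. Indeed, if $p_0\in I$ is nearest to $p\in G$, then $|p-p_0|\le10R+10\theta\dist(p_0,P_e)$. This is at most a tenth of the distance from $p_0$ to the ends of $e$.
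\end{enumerate}

\paragraph{Circuits.}
Given a state $\psi$, put $\varphi_0=\psi$ and call all its qudits \emph{live}. Round $j=1,\dots,J$ starts from the double
$$ \Phi_j=\varphi_{j-1}\otimes\bar\varphi_{j-1}, $$
with both factors placed on the same sites. It produces $\varphi_j$ by two layers of gates.
\begin{itemize}
\item Layer $2j-1$. For every long edge $e$ of $\mathcal T_j$, a unitary $U_e$ acts on the live qudits in $G_e$.
\item Layer $2j$. For every $F\in\mathcal T_j$ with more than $q$ live qudits, a unitary acts on these qudits. All but $q$ of them, chosen in advance, are then \emph{retired}, and no later gate touches them.
\end{itemize}
The \emph{region} of a gate is $G_e$ or $F$, and a gate on no qudits is the identity. A site carries at most $u$ qudits. So a tile with a gate has side at least $512R$, and all its edges are long. Every gate acts on $O(b^2J^2q)\le u^{77}$ qudits.

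We have $\varphi_j=W_j\psi_j$, where $\psi_j$ is a product of $2^j$ copies of $\psi$ or $\bar\psi$. The unitary $W_j$ contains $2^{j-i}$ replicas of round $i$, some of them conjugated. When we count gates or change one, its replicas are regarded as the same gate. The last state $\varphi_J$ has $n$ qudits, of which at most $q$ are live.

The \emph{future} of a gate consists of the gates reached from it by a chain with strictly increasing layers in which consecutive regions intersect. The future of a site consists of the gates whose regions contain it, together with their futures.

\paragraph{Descriptions.}
An edge gate of round $j$ is \emph{$\tau$-good} for $\psi$ if
$$ \|(U_e-a^{-1}K)\Phi_j\|\le\tau $$
for some $a\ge a_0$ and some $K$ of the form (\ref{cut}). Here $K_\pm$ may be any contractions on the live qudits in $N_\pm$, and $m$ any unit vector on those in $M$. A tile gate is \emph{$\tau$-good} if $\|(1-\Pi_F)\varphi_j\|\le\tau$, where $\Pi_F$ projects the qudits it retires on $\ket0$. Each condition bounds the expectation of an operator in the region of the gate. So changing a gate can affect only its own goodness and that of the gates in its future.

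Define an increasing sequence of tolerances by
$$ \tau_0=\delta,\qquad\tau_{t+1}=\tau_t^{1/8},\qquad\text{so that}\quad\tau_{4J+1}=\exp(-u^5/8). $$
A gate of layer $t$ is \emph{fine} if it is $\tau_t$-good, and \emph{fair} if it is $\tau_{2J+1+t}$-good. A \emph{description} of $\psi$ is a list of gates that are all fine for $\psi$.

\begin{rem}
The numerical steps below are matrix products, square roots, polar decompositions and Hermitian eigenvalue problems, in dimension $\exp(u^C)$. Of the last two we only use that the answer nearly attains an optimum, so degeneracies cause no difficulty. Working with $\exp(u^C)$ digits makes rounding negligible in all estimates. We store each new gate to this fixed precision, as an approximation of an exact unitary, and do not mention rounding again.
\end{rem}

In the three lemmas, $\psi$ is the ground state of an admissible Hamiltonian $H$.

\begin{lem}[Locality]
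\label{local}
The following hold for any choice of gates.
\begin{enumerate}
\item[(a)] If $O$ acts at a site $p$, then $W_j^*OW_j$ is supported within $3r_j(p)$ of $p$. The future of a site, or of a gate, contains $O(J)$ gates.
\item[(b)] Let $P$ consist of at most $16$ poles of $\mathcal T_j$, and let $\omega\ge u$. Suppose that $|p-p'|\ge\sigma_{P,\omega}(p)/2$ for all $p\in X$, $p'\in Y$. Then $X\perp_\eta Y$ with $\eta=ue^{-c\omega}$, both in $\varphi_{j-1}$ and in $\Phi_j$.
\end{enumerate}
\end{lem}
{\bf Proof:}
(a) Let the region of a gate of round $i\le j$ contain $p'$. Then $r_i(p')>1$, and by (\ref{scale}) the diameter of the region is at most $r_i(p')\le b^{i-j}r_j(p')$. Consider a chain of gates from rounds up to $j$ that starts at $p$ and runs monotonically through the layers, in either direction. It has at most two gates from each round. In the ball of radius $3r_j(p)$ around $p$ we have $r_j\le(1+3/b)r_j(p)$. The diameters along the chain therefore sum to at most
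$$ 2(1+3/b)(1-1/b)^{-1}r_j(p)<3r_j(p), $$
and the chain never leaves the ball. The ball meets $O(1)$ tiles of $\mathcal T_j$. Both claims follow.

(b) Write $\sigma=\sigma_{P,\omega}$. Poles are within $100R\le b$ of $V_j$, so
$$ 3r_{j-1}(p)\le6+3\dist(p,P)/b\le\sigma(p)/20. $$
By (a), conjugation by $W_{j-1}$ maps the algebras of $X$ and $Y$ into the algebras of two regions that are still separated by $\sigma/4$. Apply Proposition~\ref{wedge} to these regions in each of the at most $u$ copies of $\psi$ or $\bar\psi$.
\hfill$\square$

\medskip
The next lemma extracts accurate marginals from a much less accurate circuit.

\begin{lem}[Evaluation]
\label{eval}
Suppose that all but at most $u^{38}$ gates are fair for $\psi$. From $H$ and the gates one can compute, to accuracy $\delta$ and in time $\exp(u^C)$, the reduced state of $\psi$ on any $u$ sites, and the reduced state of the qudits entering any gate.
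\end{lem}
{\bf Proof:}
We first show that $\varphi_J$ is concentrated on strings with few non-zero entries. Fix a round $j$, and call a tile $F$ excited when a measurement of $\Pi_F$ in $\varphi_j$ gives zero. For a tile with a fair gate this has probability at most $\tau_{4J+1}^2\le1/(en)$.

Call two tiles close if their distance is at most $20$ times the larger side. By (\ref{scale}) each tile is close to $O(1)$ others. By Lemma~\ref{local}(a), $W_j^*\Pi_FW_j$ is supported within $9\side F$ of $F$. If $F'$ is not close to $F$, the two supports are at least $2\side F$ apart. We may thus apply Proposition~\ref{wedge} with $\omega=R$ and $P$ the centre of $F$, taking for $Y$ the union of the supports of any such tiles $F'$. Removing one tile at a time, we find that $k$ tiles with fair gates, no two of them close, are all excited with probability at most
$$ (en)^{-k}+kue^{-cR}. $$

If more than $u^{38}+Ck$ tiles are excited, they include such a family of $k$ tiles. There are at most $n^k$ families. For $k=3u^{17}$ the event therefore has probability at most $e^{-k}+n^kkue^{-cR}\le2\delta^3$. Retired qudits are never touched again, so the same bound holds in $\varphi_J$ for every replica of every round. There are at most $u$ of these. Let $\mathcal V$ be the span of the product basis vectors with at most $u^{117}$ non-zero entries. We conclude that $\varphi_J$ has weight at most $2u\delta^3$ outside $\mathcal V$. Also $\dim\mathcal V\le\exp(u^C)$.

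The vector $\varphi_J$ is the unique ground state of $\tilde H=W_JH_JW_J^*$, where $H_J$ is the sum of $u$ copies of $H$ or $\bar H$. This operator has gap at least $\gamma$ and norm at most $3n$. By Lemma~\ref{local}(a) each of its terms acts on at most $u^C$ qudits. So the matrix of $\tilde H$ compressed to $\mathcal V$ can be computed and diagonalized in time $\exp(u^C)$. Let $\xi$ be a lowest eigenvector. Comparing its energy with that of the normalized projection of $\varphi_J$ on $\mathcal V$ gives
$$ \gamma\big(1-|\langle\xi,\varphi_J\rangle|^2\big)\le6n\cdot2u\delta^3. $$
Hence the states $\xi$ and $\varphi_J$ differ by at most $\delta$ in trace norm.

Each required marginal belongs to an intermediate state of the circuit $W_J$. Conjugating its matrix units by the remaining gates gives operators on at most $u^C$ qudits, again by Lemma~\ref{local}(a). We evaluate these in $\xi$.
\hfill$\square$

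\begin{lem}[Repair]
\label{repair}
Let $\delta\le\tau\le\tau_{4J}$, and suppose that all gates in layers before $t$ are $\tau$-good for $\psi$. For any gate of layer $t$, a $\tau^{1/8}$-good replacement can be computed in time $\exp(u^C)$ from a $\delta$-approximation of the reduced state entering it.
\end{lem}
{\bf Proof:}
It suffices to achieve the tolerance $Cna_0^{-8}\tau^{1/4}$, because $\tau^{1/8}\le\exp(-u^5/8)$. Let $j$ be the round of the gate. Project all retired qudits of $\varphi_{j-1}$ on $\ket0$ and normalize. The result $\varphi$ satisfies
\begin{equation}
\label{live}
\|\varphi-\varphi_{j-1}\|\le2\sqrt n\,\tau.
\end{equation}
We regard $\varphi$ as a pure state of the live qudits, and denote its double by $\Phi$.

\emph{Edge gates.} The given approximation yields a state $\tilde\rho$ on the live qudits of $\varphi$ in $G_e$, within $5\sqrt n\,\tau$ of their marginal. By Uhlmann's theorem it has a purification $\tilde\varphi$ within $C\sqrt{n\tau}$ of $\varphi$. We count the auxiliary system as part of $G_e^c$.

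By the definition of the regions and Lemma~\ref{local}(b) with $\omega=u$, the vector $\tilde\varphi$ satisfies the first two hypotheses in (\ref{hyp}). By (G1) and the same lemma with $\omega=R$, it satisfies the third with $\eta=C\sqrt{n\tau}$. By (G2), $Z$ holds $O(u^3)$ qudits. Lemma~\ref{island}, applied to $\tilde\rho$, gives $U_e$, $K$ and $a\ge a_0$ with error at most $\sqrt{2\eta}/a_0$ on the double of $\tilde\varphi$. Returning to $\Phi_j$ adds at most $C\sqrt{n\tau}/a_0$.

\emph{Tile gates.} By (G3), the only edge gates of round $j$ that touch $F$ are those of its own edges. So the marginal entering the gate is that of $\chi=\prod_eU_e\,\Phi_j$, the product being over the edges of $F$. Let $K_e,a_e$ witness that $U_e$ is $\tau$-good. Operators at different edges commute. Replacing one factor at a time and using (\ref{live}), we get
\begin{equation}
\label{replace}
\Big\|\chi-\prod_ea_e^{-1}K_e\,\Phi\Big\|\le C\sqrt n\,a_0^{-8}\tau.
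\end{equation}

We apply Lemma~\ref{rank} to $\prod_eK_e\Phi$. Let $P$ be the set of poles on $\partial F$, and put
\begin{align*}
E&=\{\dist(\cdot,\partial F)<\sigma_{P,u}\},& X&=F\setminus E,& Y&=F^c\setminus E,\\
Z&=\{\dist(\cdot,P)\le R/\theta\},& M&=\textstyle\bigcup_eM_e.
\end{align*}
There are three hypotheses to check.

First, in the diamond of $e$ the distance to $\partial F$ is $|h|$, and $\sigma_e\ge\sigma_{P,u}$. By (G1), one of the regions $N_\pm$ of $e$ lies in $X$ and the other in $Y$. So $\prod_eK_e$ has the form $\ket0\bra mK_XK_Y$.

Second, let $p\in E\setminus Z$, and let $e$ be a nearest edge of $F$. Then $\dist(p,P_e)>1000R$ and $\dist(p,e)<\sigma_e(p)\le2\theta\dist(p,P_e)$. Since $e\setminus I$ lies within $100R$ of the poles, $p$ projects on $I$. Hence $p\in M_e$, and $E\subseteq M\cup Z$.

Third, for $p\in X\setminus Z$ and $p'\in Y$ we have
$$ |p-p'|\ge\sigma_{P,u}(p)\ge\theta\dist(p,P)\ge\sigma_{P,R}(p)/2. $$
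By Lemma~\ref{local}(b) and (\ref{live}), $(X\setminus Z)\perp_\eta(Y\setminus Z)$ in $\Phi$ with $\eta=C\sqrt n\,\tau$.

The region $Z$ holds $O(uR^2)=O(u^{37})$ qudits, so $(\dim Z)^2d^{-q/2}\le\delta$. Lemma~\ref{rank} with $r=d^q$, combined with (\ref{replace}), shows that $\chi$ is within $\nu=Ca_0^{-8}\sqrt{n\tau}$ of a vector whose marginal on the live qudits of $F$ has rank at most $d^q$. The span of the $d^q$ leading eigenvectors of the given approximate marginal therefore misses a weight of at most $\nu^2+2\delta$ in $\chi$. As the gate we take a unitary that maps this span onto the range of $\Pi_F$.
\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem~\ref{full}:}
For part 1, let every gate be the identity. All gates are $0$-good for $\ket0$, with $K_\pm=1$, $m=\ket0$ and $a=1$. Part 2 is contained in Lemma~\ref{eval}.

For part 3, start from the description of $\psi$. Consider a gate outside the future of the sites in $S$. The square of its error is the expectation of an operator of norm at most $4a_0^{-2}$, supported outside $S$, in at most $u$ copies of the ground state. Passing from $\psi$ to $\psi'$ changes it by at most $4u\delta a_0^{-2}$. So the gate is $\tau_{2J+1}$-good for $\psi'$, and in particular fair. From now on goodness refers to $\psi'$, and Lemma~\ref{eval} is used with $H'$.

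Let $\mathcal G$ be a set of at most $u^{38}$ gates that contains the future of each of its members. Suppose that all other gates are fair. To \emph{sweep} $\mathcal G$, visit its members in order of layers and replace each by a fair gate. This is possible. Gates outside $\mathcal G$ are unaffected, so Lemma~\ref{eval} supplies the marginals throughout. When a gate of layer $t$ is visited, all earlier layers are fair, so Lemma~\ref{repair} applies with $\tau=\tau_{2J+t}$. After the sweep all gates are fair.

First sweep the future of $S$, which contains $O(Ju^{37})\le u^{38}$ gates. Then go through all gates in order of layers, and for each gate $g$ do the following.
\begin{enumerate}
\item[(i)] Replace $g$ by a fine gate. If $g$ is in layer $t$, all earlier layers are already fine, so Lemmas~\ref{eval} and~\ref{repair} apply with $\tau=\tau_{t-1}$.
\item[(ii)] Sweep the future of $g$, which contains $O(J)$ gates.
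\end{enumerate}
The future of $g$ lies in later layers, so gates that have been made fine stay fine. At the end we have a description of $\psi'$, with the same layout and the same tolerances as before. The number of replacements is polynomial in $L$, and each takes time $\exp(u^C)$.
\hfill$\square$

\medskip
Some questions remain open. Our running time is not polynomial. The number of copies doubles in each round, which is one reason for taking only about $\sqrt{\log L}$ rounds with a large change of scale in each. We do not know whether polynomial or quasi-polynomial time is possible. We make no claim about sampling all $L^2$ spins, a task believed to be hard already for circuits of constant depth \cite{TD}. The restriction to nearest neighbours is inherited from the statement of Proposition~\ref{import}, and the rest of the argument works for any finite range. The restriction to the plane is essential to the method: in three dimensions the faces of a tile meet along lines, and the regions $Z$ are no longer small.

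\end{document}
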